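\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{S}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\kbar}{\overline{k}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{The Noether Problem for quasi-split exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E08, 14M20, 20G41}
\keywords{Noether Problem, rationality, exceptional groups, triality}

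\begin{document}

\begin{abstract}
We prove that the quasi-split simply connected group of outer type $E_6$ has a stably rational classifying stack, for every quadratic extension of a field of characteristic $\neq 2$. We obtain the same conclusion for all quasi-split simply connected groups of exceptional type other than $E_8$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a smooth linear algebraic group over a field $k$, and let $V$ be a representation of $G$ which is generically free, in the sense that a general vector has trivial scheme-theoretic stabilizer. The Noether Problem is to decide whether $k(V)^G$ is rational, or at least stably rational, over $k$. The answer to the stable version does not depend on $V$. When it is positive, one says that $BG$ is stably rational. In that case $G$ has a generic torsor over a purely transcendental extension of $k$, so that the objects classified by $G$ can be described by independent parameters.

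For finite groups the problem goes back to E.~Noether, and the case of the alternating groups was settled only recently~\cite{alt}. For $\PGL_n$, stable rationality is known when $n$ divides $420$; see~\cite{belmans} for the history. F.~A.~Bogomolov~\cite{bogomolov} announced a positive answer for simply connected complex groups (with the exception of $E_8$), but his argument contains an error; see~\cite[Introduction]{rs}. After work of V.~Kordonski{\u\i}~\cite{kordonskii}, J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc~\cite{cts} and A.~Merkurjev~\cite{merkurjev}, Z.~Reichstein and F.~Scavia~\cite{rs} proved that $BG$ is stably rational in characteristic $\neq 2$ for the split groups $G_2$ and $\Spin_n$, $n\leq 14$.

The connected groups just mentioned are split. Over a non-closed field the exceptional groups also have outer forms, and their stable rationality cannot be tested over the algebraic closure. Our main result concerns the largest of these.

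\begin{thm}\label{thm.main}
Let $k$ be a field of characteristic $\neq 2$, let $a\in k^\times$, and let $G_a$ be the quasi-split simply connected group of type $E_6$ attached to the quadratic \'etale algebra $k[\sqrt a\,]$. Then $BG_a$ is stably rational over $k$.
\end{thm}

In characteristic $\neq 2,3$, the group $G_a$ is the identity component of the automorphism group of a $56$-dimensional Brown algebra of discriminant $a$; see~\cite{garibaldi}. Thus Brown algebras of prescribed discriminant have a rational parametrization. The other types below either follow from the proof of Theorem~\ref{thm.main} or are much easier.

\begin{thm}\label{thm.all}
Let $k$ be a field of characteristic $\neq 2$, and let $G$ be a quasi-split simply connected $k$-group of type $G_2$, ${}^3D_4$, ${}^6D_4$, $F_4$, ${}^1E_6$, ${}^2E_6$ or $E_7$. Then $BG$ is stably rational over $k$.
\end{thm}

Twisting $G$ and $V$ by a $G$-torsor does not change $k(V)^G$. Hence Theorem~\ref{thm.all} holds for every simply connected group of these types with trivial Tits class. The paper falls short of a solution for all simply connected groups: it says nothing about $E_8$, or about Merkurjev's conjecture~\cite{merkurjev} on spinor groups of large rank.

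The proof of Theorem~\ref{thm.main} goes as follows. In Section~\ref{sect.normalizer} we use a slice to replace $G_a$ by the normalizer of $\Spin_8$. This step is standard; R.~L\"otscher and M.~MacDonald~\cite{lm} used slices to bound the essential dimension of exceptional groups. We are then left with a generically free action, on triples of planes permuted by triality, and we compute its invariants in Section~\ref{sect.planes}. They describe a point on a double cover of affine $3$-space, branched along a cubic surface of Fricke type, together with a point on an associated elliptic curve. The key step is a duality between two such cubics (Section~\ref{sect.duality}), which turns the problem into a single norm equation. In Section~\ref{sect.e6} we remove the triality twist from this equation and solve it. Section~\ref{sect.rest} contains the proof of Theorem~\ref{thm.all}.

\section{Preliminaries on the Noether Problem}\label{sect.prelim}

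Throughout, $\operatorname{char}(k)\neq 2$. We write $\approx$ for stable isomorphism of fields over $k$. In such a formula $BG$ stands for $k(V)^G$, with $V$ generically free. When the indices $i,j,l$ occur together, $\{i,j,l\}=\{1,2,3\}$.

We will often use the no-name lemma~\cite[Lemma 2.1]{rv}: if $G$ acts generically freely on $X$, and $E$ is a $G$-vector bundle on an invariant dense open subset of $X$, then $k(E)^G$ and $k(\mathbb P(E))^G$ are rational over $k(X)^G$.

\begin{lemma}\label{lem.slice}
Let $H\subset N\subset G$ be smooth groups, with $H$ and $G$ connected, such that $N(\kbar)$ is the normalizer of $H$ in $G(\kbar)$. Let $M$ be a representation of $G$, and let $M_0\subset M$ be an $N$-stable subspace fixed pointwise by $H$. Suppose that for a general $v\in M_0(\kbar)$

\smallskip
(i) the map $\mathfrak g/\mathfrak n\to M/M_0$, $\xi\mapsto \xi v$, is bijective, and

(ii) the stabilizer of $v$ in $N$ has the same dimension as $H$.

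\smallskip\noindent
Then $BG\approx BN$.
\end{lemma}

\begin{proof}
By (i), the map $G\times^N M_0\to M$ is \'etale at $[1,v]$. Its fiber over $v$ contains $[g,v]$ for every $g$ fixing $v$. So the reduced identity component of the stabilizer of $v$ in $G$ lies in $N$, and equals $H$ by (ii). Since the source and the target have the same dimension, every point $[g,v']$ over a general $v$ has $v'$ satisfying (i) and (ii). Then $gHg^{-1}=H$, whence $g\in N$ and $[g,v']=[1,v]$. The map is therefore birational, and $k(M\times V)^G=k(M_0\times V)^N$ for any generically free representation $V$ of $G$.
\end{proof}

We also need some classical facts on $2\times2\times2$ tensors; cf.~\cite{bhargava}. Let $U_1,U_2,U_3$ be copies of $k^2$, with basis $e_+,e_-$, and let $C=U_1\otimes U_2\otimes U_3$. We identify binary quadratic forms with $\sltwo$, equivariantly and in such a way that the square of a matrix is the discriminant of the form. If $c=e_+\otimes c_++e_-\otimes c_-\in C$, where $c_\pm$ are $2\times 2$ matrices, put
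\[ A_1(c)=\det(e_+c_++e_-c_-)\in\mathfrak{sl}(U_1), \]
and define $A_2(c)$, $A_3(c)$ in the same way. The three forms have the same discriminant, Cayley's hyperdeterminant $\Det(c)$. For $a\neq0$ let $C_a=\{\Det=a\}$. Over $\kbar$ this is a single $\SL_2^3$-orbit. It contains $\sqrt a\,e_+^{\otimes3}+e_-^{\otimes 3}$, whose stabilizer is the $2$-dimensional diagonal torus $t_1t_2t_3=1$.

For $x=(x_1,x_2,x_3)\in\sltwo^3$ put $C(x)=\{c\in C : x_1c=x_2c=x_3c\}$, where $x_i$ acts on the factor $U_i$. If $x_1=x_2=x_3\neq 0$ is diagonal, then $C(x)$ consists of the tensors $\lambda e_+^{\otimes3}+\mu e_-^{\otimes3}$, and for these $A_i=\lambda\mu\, e_+e_-$. Conversely, if such a tensor with $\lambda\mu\neq0$ lies in $C(x)$, then the $x_i$ are diagonal and equal. This proves the following.

\begin{lemma}\label{lem.cube}
(a) If $x_1^2=x_2^2=x_3^2\neq0$, then $C(x)$ is a plane, and the tensors $c$ with $A_i(c)=x_i$ for all $i$ form a hyperbola in it, centered at $0$.

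(b) If $\Det(c)\neq 0$, the triples $x$ with $c\in C(x)$ form the line spanned by $(A_1(c),A_2(c),A_3(c))$. \qed
\end{lemma}

If $Q$ is a quaternion algebra, $Q^0$ denotes its subspace of pure quaternions.

\begin{lemma}\label{lem.sigma}
Let $F/K$ be a separable cubic extension, and let $Q$ be a quaternion $F$-algebra whose corestriction to $K$ is split. Then the $K$-variety $\Sigma(Q)=\{x\in Q^0 : x^2\in K\}$ is stably rational.
\end{lemma}

\begin{proof}
The corestriction is the endomorphism algebra of an $8$-dimensional $K$-space $C'$. Over a separable closure of $K$, the space $C'$ becomes $C$, and $\Sigma(Q)$ becomes $\{x\in\sltwo^3 : x_1^2=x_2^2=x_3^2\}$. The condition $c\in C(x)$ is defined over $K$. By Lemma~\ref{lem.cube}, the pairs $(x,c)$ with $x^2\neq0$ and $c\in C(x)$ form a vector bundle of rank $2$ over a dense open subset of $\Sigma(Q)$, and this bundle is birational to a line bundle over an open subset of $C'$.
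\end{proof}

\section{The normalizer of $\Spin_8$ in $E_7$}\label{sect.normalizer}

For the facts recalled here see~\cite[Chapters VIII--X]{kmrt} and~\cite{springer}. The split Albert algebra is $J=k^3\oplus O_1\oplus O_2\oplus O_3$, where each $O_i$ is a copy of the split octonions. Its cubic norm is
\[ \xi_1\xi_2\xi_3-\textstyle\sum_i\xi_iq(x_i)+T(x_1,x_2,x_3), \]
with $q$ quadratic and $T$ trilinear. Put $\ang{x,y}=q(x+y)-q(x)-q(y)$, and define products $O_j\times O_l\to O_i$ by $\ang{x_i,x_jx_l}=T(x_1,x_2,x_3)$. They satisfy $q(x_jx_l)=q(x_j)q(x_l)$. The automorphism group of $(O_1,O_2,O_3,q,T)$ is $H=\Spin_8$. Its normalizer in $F_4=\operatorname{Aut}(J)$ is $H\rtimes\Sym_3$, where $\Sym_3$ permutes the $O_i$ and preserves $q$ and $T$.

The split simply connected group $E_7\supset F_4$ acts on $V=k\oplus J\oplus J\oplus k$. The roots orthogonal to those of $H$ give three copies of $\SL_2$, one for each diagonal idempotent of $J$, and $\Sym_3$ permutes them. Set
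\[ N^0=H\cdot\SL_2^3,\qquad N=N^0\rtimes \Sym_3 . \]
The kernel of $H\times\SL_2^3\to N^0$ has order $4$. If $T_H$ is a split maximal torus of $H$, its centralizer in $E_7$ is $T_H\cdot\SL_2^3$. Since $H\rtimes\Sym_3$ induces all automorphisms of $H$, it follows that $N(\kbar)$ is the normalizer of $H$. We have
\[ V=C\oplus W,\quad W=\bigoplus_i O_i\otimes U_i,\qquad
\mathfrak e_7=\mathfrak n\oplus\mathfrak m,\quad \mathfrak m=\bigoplus_iO_i\otimes U_j\otimes U_l . \]
On each summand of $\mathfrak m$, the action map $\mathfrak m\otimes C\to W$ is a multiple of the contraction along $U_j\otimes U_l$. The multiple is non-zero because $V$ is minuscule. The quartic invariant of $V$ restricts to $\Det$ on $C$, and the stabilizer of a vector where it does not vanish is a smooth simply connected group of type $E_6$.

Choose $c_a\in C_a(k)$, for example $\frac a4 e_+^{\otimes 3}+e_+e_-e_-+e_-e_+e_-+e_-e_-e_+$. Its stabilizer $T_a$ in $\SL_2^3$ is a product of two norm one tori of $k[\sqrt a\,]$. In the stabilizer of $c_a$ in $E_7$, the centralizer of the split torus $T_H$ is the torus $T_H\cdot T_a$. Hence this stabilizer is quasi-split, and it is split by an extension of $k$ exactly when $a$ becomes a square. It is therefore the group $G_a$.

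We will see in Proposition~\ref{prop.planes} that $N$ acts generically freely on $W$. Put
\[ \mathbb K=k(W)^{N^0},\qquad F=\mathbb K^{\ang{(23)}},\qquad K=\mathbb K^{\Sym_3}. \]
Let $Q$ be the quaternion $F$-algebra of rational maps $W\dashrightarrow\operatorname{End}(U_1)$ that are equivariant under $N^0\rtimes\ang{(23)}$. Let $\cP_a(Q)$ be the Weil restriction, from $F$ to $K$, of the affine quadric $\{x\in Q^0 : x^2=a\}$.

\begin{prop}\label{prop.reduction}
We have $BE_7\approx K$ and $BG_a\approx K(\cP_a(Q))$.
\end{prop}

\begin{proof}
If $\Det(c')\neq0$, contraction with $c'$ maps $U_j\otimes U_l$ onto $U_i$. So for a general $c$, contraction with the pair $(c',c)$ is a bijection $\mathfrak m\to W\oplus W$. This pair has a finite stabilizer in $\SL_2^3$. Lemma~\ref{lem.slice}, applied to $C\oplus C\subset V\oplus V$, gives $BE_7\approx BN\approx K$.

Let $N_a$ be the stabilizer of $c_a$ in $N$. It is smooth, $N/N_a\simeq C_a$, and $\mathfrak g_a/\mathfrak n_a$ is the annihilator of $c_a$ in $\mathfrak m$. By the previous paragraph, Lemma~\ref{lem.slice} applies to $H\subset N_a\subset G_a$ and $C\subset V$. Thus $BG_a\approx BN_a$. Let $\mu_2\subset N$ be the center of $E_7$. By~\cite[Lemma 3.3(c), Example 3.5]{rs},
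\[ BN_a\approx B(N_a\times\mu_2)\approx k\big(W\times (C_a/\pm1)\big)^N . \]
By Lemma~\ref{lem.cube}(a), $C_a/\pm1$ is equivariantly birational to the projectivization of the vector bundle with fibers $C(x)$ over $\{x\in\sltwo^3 : x_1^2=x_2^2=x_3^2=a\}$. The twist of the base by the generic $N$-torsor over $K$ is $\cP_a(Q)$, and we conclude by the no-name lemma.
\end{proof}

\section{Invariants of three planes}\label{sect.planes}

In this section and the next, sums and products over $i$ run from $1$ to $3$.

\begin{prop}\label{prop.planes}
The group $N$ acts generically freely on $W$. Moreover, there is a field generated over $k$ by eleven independent variables $p_i,\beta_i,h_i,\beta_0,\Delta$ and by two elements $z,w$, satisfying
\begin{align}
z^2&=2p_1p_2p_3+\textstyle\sum p_i^2+2\sum\beta_ip_i+\Delta+2\beta_0-1,\label{e.z}\\
\Delta w^2&=(\Delta\beta_0+\beta_1\beta_2\beta_3)^2-\textstyle\prod(\beta_i^2-\Delta),\label{e.w}
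\end{align}
with the following properties.

\smallskip
(a) Let $s_i$ change the signs of $p_j,p_l,\beta_j,\beta_l,h_i,z,w$ and fix the other generators. Then $\mathbb K$ is the fixed field of $\ang{s_1,s_2,s_3}\simeq(\Z/2\Z)^3$.

(b) The group $\Sym_3$ permutes the $p_i$, the $\beta_i$ and the $h_i$. It fixes $\beta_0,\Delta,w$ and acts on $z$ by the sign character.

(c) $Q\simeq\big(h_1^2,\ w^2h_1^2(\beta_1^2-\Delta)\big)$ over $F$.
\end{prop}

\begin{proof}
A point of $W$ consists of six vectors $x_i^\pm\in O_i$. It determines three binary quadratic forms, by restricting $q$, and a tensor $c\in C$ with entries $c_{\pm\pm\pm}=T(x_1^\pm,x_2^\pm,x_3^\pm)$.

Using $\SL_2^3$ we reduce to the subvariety $W_0$ where the six vectors are isotropic and $h_i:=\ang{x_i^+,x_i^-}\neq0$. What remains of each $\SL_2$ is the normalizer of its diagonal torus. Dividing $x_i^+$ by $h_i$ identifies $W_0$ with $X\times\mathbb G_m^3$, where $X\subset W_0$ is given by $h_1=h_2=h_3=1$. Let $T_3$ be the diagonal torus of $\SL_2^3$ and $\mathbb F=k(X)^{H\times T_3}$. Then
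\[ \mathbb K=\mathbb F(h_1,h_2,h_3)^{\ang{s_1,s_2,s_3}}, \]
where the Weyl reflection $s_i$ changes the sign of $h_i$ and acts on $\mathbb F$ by exchanging $x_i^+$ and $x_i^-$. We work on $X$ until the last paragraph of the proof.

\smallskip
\emph{Symmetric invariants.} Put $p_i=2\ang{x_j^+x_l^+,x_j^-x_l^-}-1$ and
\begin{gather*}
r_0=c_{+++}c_{---},\quad r_1=c_{-++}c_{+--},\quad r_2=c_{+-+}c_{-+-},\quad r_3=c_{++-}c_{--+},\\
\kappa=c_{+++}c_{+--}c_{-+-}c_{--+},\qquad \kappa'=c_{---}c_{-++}c_{+-+}c_{++-},\\
\beta_0=2(r_0+r_1+r_2+r_3),\qquad \beta_i=\beta_0-4(r_0+r_i),\\
\Delta=4\Det(c),\qquad w=16(\kappa-\kappa').
\end{gather*}
These transform as stated in (a) and (b). For $p_i$ this uses the linearized composition law $\ang{x_j^+x_l^+,x_j^-x_l^-}+\ang{x_j^+x_l^-,x_j^-x_l^+}=1$. The middle coefficient of $A_1(c)$ is $-\beta_1/2$. If $A^+$ and $A^-$ are the outer coefficients, then
\begin{equation}\label{e.outer}
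\beta_1^2-\Delta=16A^+A^-=16(r_0r_1+r_2r_3-\kappa-\kappa').
\end{equation}
Write $\sigma=\beta_0^2-\sum\beta_i^2$. From $8r_0=\beta_0-\sum\beta_i$ and $8r_i=\beta_0-\beta_i+\beta_j+\beta_l$ we get
\[ 16(\kappa+\kappa')=\Delta+\sigma/2,\qquad 8^4\kappa\kappa'=8^4r_0r_1r_2r_3=\sigma^2-8\beta_0\beta_1\beta_2\beta_3-4\sum_{i<j}\beta_i^2\beta_j^2 . \]
Hence $w^2=\Delta(\Delta+\sigma)+2\beta_0\beta_1\beta_2\beta_3+\sum_{i<j}\beta_i^2\beta_j^2$, which is~\eqref{e.w}.

\smallskip
\emph{A model of triality.} Let $Y=k^4$. We give $\Lambda^2Y$ the form $q(\omega)=\frac12\omega\wedge\omega$, and use it to identify $\Lambda^2Y^*$ with $\Lambda^2Y$. Let $O_1$ be the orthogonal sum of $\Lambda^2Y$ and a hyperbolic plane with isotropic basis $x^+,x^-$, $\ang{x^+,x^-}=1$. Let $O_2=O_3=Y\oplus Y^*$, with $q(u,\phi)=\phi(u)$. The product
\[ (u,\phi)(u',\phi')=\phi(u')\,x^++\phi'(u)\,x^-+u\wedge u'+\phi\wedge\phi' \]
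is multiplicative for $q$. Choosing vectors of norm $1$ in $O_2$ and $O_3$ turns it into a split unital composition algebra, so this triple is isomorphic to the one in $J$. Multiplication by $x^+$ and $x^-$ sends $(u,\phi)\in O_2$ to $(u,0)$ and $(0,\phi)$, and sends $(u',\phi')\in O_3$ to $(0,\phi')$ and $(u',0)$.

The variety of hyperbolic pairs in $O_1$ is $H/\Spin_6=H/\SL(Y)$. So we may assume $x_1^\pm=x^\pm$ and replace $H$ by $\SL(Y)$. Write $x_2^+,x_2^-,x_3^+,x_3^-$, in this order, as $(u_1,\phi_1),\dots,(u_4,\phi_4)$. Put
\[ \mu_{rs}=\phi_r(u_s),\qquad \delta=\det(u_1,\dots,u_4),\qquad\delta'=\det(\phi_1,\dots,\phi_4). \]
Then $\delta\delta'=\det\mu$, and the definitions give
\[ \mu=\begin{pmatrix}
0&\frac{1-p_3}2&c_{-++}&c_{-+-}\\[2pt]
\frac{1+p_3}2&0&c_{--+}&c_{---}\\[2pt]
c_{+++}&c_{+-+}&0&\frac{1+p_2}2\\[2pt]
c_{++-}&c_{+--}&\frac{1-p_2}2&0\end{pmatrix}. \]
Where $\delta\neq0$, the group $\SL(Y)$ acts freely, with quotient map $(\mu,\delta)$. Thus $H$ acts generically freely on $X$, and $k(X)^H$ is freely generated by $p_2,p_3,\delta$ and the eight entries of $c$. Next,
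\[ \ang{x_2^+x_3^+,x_2^-x_3^-}=r_0+r_1-\delta-\delta'+(\mu_{21}\mu_{43}-r_3)+(\mu_{12}\mu_{34}-r_2), \]
that is,
\begin{equation}\label{e.sum}
-2(\delta+\delta')=\beta_1+p_1+p_2p_3 .
\end{equation}
Expanding $\det\mu$ over the nine derangements gives
\begin{multline*}
\det\mu=\mu_{12}\mu_{21}\mu_{34}\mu_{43}+r_0r_1+r_2r_3-\kappa-\kappa'\\
-\mu_{12}\mu_{43}r_0-\mu_{21}\mu_{34}r_1-\mu_{21}\mu_{43}r_2-\mu_{12}\mu_{34}r_3,
\end{multline*}
and so, by~\eqref{e.outer},
\begin{equation}\label{e.prod}
16\delta\delta'=(1-p_2^2)(1-p_3^2)+\beta_1^2-\Delta-2(\beta_0+\beta_2p_2+\beta_3p_3-\beta_1p_2p_3).
\end{equation}
Put $z=2(\delta-\delta')$. Then~\eqref{e.sum} and~\eqref{e.prod} give~\eqref{e.z}. They also show that the connected group $T_3$ fixes $\delta$. The $T_3$-invariant Laurent monomials in the entries of $c$ are generated by $r_0,\dots,r_3,\kappa$. Therefore
\[ \mathbb F=k(p_2,p_3,\delta,r_0,\dots,r_3,\kappa)=k(p_i,\beta_i,\beta_0,\Delta,z,w). \]
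This field has transcendence degree $8$, so $p_i,\beta_i,\beta_0,\Delta$ are independent.

\smallskip
\emph{The action on $z$.} Since $z^2$ is invariant, $(\Z/2\Z)^3\rtimes\Sym_3$ acts on $z$ by a character. The reflection $s_2$ changes the signs of $\delta$ and $\delta'$. Hence it changes the sign of $z$, and so do its conjugates $s_1,s_3$. Now identify $Y$ with $Y^*$ by the standard basis. Exchange $O_2$ and $O_3$ by $(u,\phi)\mapsto(\phi,u)$, fix $x^\pm$, and act on $\Lambda^2Y$ by minus the Hodge star. This map preserves $q$ and the product, so it differs from $(23)$ by an element of $H$. It replaces $(u_1,\dots,u_4)$ by $(\phi_3,\phi_4,\phi_1,\phi_2)$, and therefore exchanges $\delta$ and $\delta'$. This proves (a) and (b).

\smallskip
\emph{Generic freeness.} The group $(\Z/2\Z)^3\rtimes\Sym_3$ acts faithfully on $k(h_1,h_2,h_3)$. So the stabilizer in $(H\times\SL_2^3)\rtimes\Sym_3$ of a general point of $W_0$ lies in $H\times T_3$. It meets $H$ trivially, and its image in $T_3$ fixes $c$, hence lies in the group $\{t_i^2=1,\ t_1t_2t_3=1\}$ of order $4$. The stabilizer is therefore the kernel of the map to $N$.

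\smallskip
\emph{The algebra $Q$.} The restriction of $q$ to the first plane and the form $A_1(c)$ are elements of $Q^0$. On $W_0$ the first has square $h_1^2$. By~\eqref{e.outer} and homogeneity, the component of the second orthogonal to the first has square $-(h_1h_2h_3)^2(\beta_1^2-\Delta)/4$. Since $wh_1h_2h_3$ and $w^2$ lie in $K$, we obtain $Q\simeq(h_1^2,-w^2(\beta_1^2-\Delta))$. As $(h_1^2,-h_1^2)$ is split, (c) follows.
\end{proof}

\section{A duality for cubic polynomials}\label{sect.duality}

Let $\cZ$ be the hypersurface
\begin{equation}\label{e.Z}
t^2-d\eta^2=\prod_{i=1}^3(b_i^2-d\,g_i^2),\qquad g_i\in\sltwo,\quad b_i,d,t,\eta\in\mathbb A^1 .
\end{equation}
The group $\PGL_2$ conjugates the $g_i$, and $\Sym_3$ permutes the pairs $(g_i,b_i)$. Put $K_1=k(\cZ)^{\PGL_2\times\Sym_3}$. The goal of this section is the following result.

\begin{prop}\label{prop.duality}
The fields $K$ and $K_1$ become isomorphic after one variable is adjoined to each. The isomorphism identifies the two natural $\Sym_3$-extensions, and takes $Q$ to the algebra $(g_1^2,\ b_1^2-d\,g_1^2)$.
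\end{prop}

Let $S(X_1,X_2,X_3)$ be a cubic polynomial whose part of degree $3$ is a multiple of $X_1X_2X_3$. Let $\varphi_S(x)=\sum_{n=0}^4\varphi_nx^n$ be the determinant of the symmetric $3\times3$ matrix of the conic $S(x,X_2,X_3)$. The symmetric matrices whose value on the vector $(x^2,x,1)$ is $\varphi_S(x)$ are
\[ \G(S,y)=\begin{pmatrix}\varphi_4&\varphi_3/2&y\\ \varphi_3/2&\varphi_2-2y&\varphi_1/2\\ y&\varphi_1/2&\varphi_0\end{pmatrix}. \]
We call them the Gram matrices of $\varphi_S$, and we call $y$ the corner. This pencil of conics is familiar from $2$-descent: its determinant is the cubic resolvent of $\varphi_S$. If $\G$ is a Gram matrix of a quartic $\varphi(x)$ with corner $y$, and
\[ \Theta_{p,\lambda}=\begin{pmatrix}\lambda^2&2p\lambda&p^2\\0&\lambda&p\\0&0&1\end{pmatrix}, \]
then $\Theta_{p,\lambda}^T\G\,\Theta_{p,\lambda}$ is a Gram matrix of $\varphi(p+\lambda x)$, with corner
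\begin{equation}\label{e.corner}
\lambda^2\big(\varphi_4p^2+\varphi_3p/2+y\big).
\end{equation}
We write $[\G]$ for the quaternion algebra of the conic $\G$. If the leading principal minors $M_1,M_2,M_3$ of $\G$ are non-zero, then $[\G]=(-M_2,-M_1M_3)$.

\begin{lemma}\label{lem.fricke}
Let $S=2X_1X_2X_3+\sum\alpha_iX_i^2+2\sum b_iX_i+\gamma$, and put
\[ D=\gamma+2y-\alpha_1\alpha_2\alpha_3,\quad t=D(\alpha_1\alpha_2\alpha_3-y)+b_1b_2b_3,\quad n_i=b_i^2-\alpha_iD . \]
Then the first two leading minors of $\G(S,y)$ are $-\alpha_1$ and $-n_1$, and
\[ D\det\G(S,y)=t^2-n_1n_2n_3 . \]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{e.quartic}
\varphi_S=(\alpha_1x^2+2b_1x+\gamma)(\alpha_2\alpha_3-x^2)+2b_2b_3x-\alpha_3b_2^2-\alpha_2b_3^2 .
\end{equation}
Add $\alpha_2\alpha_3$ times the first row and column of $\G(S,y)$ to the third. The result is
\[ \begin{pmatrix}-\alpha_1&-b_1&y-\alpha_1\alpha_2\alpha_3\\ -b_1&-D&b_2b_3\\ y-\alpha_1\alpha_2\alpha_3&b_2b_3&\alpha_2\alpha_3D-\alpha_3b_2^2-\alpha_2b_3^2\end{pmatrix}. \]
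Its four $2\times2$ minors containing the central entry are $-n_1$, $-t$, $-t$ and $-n_2n_3$. The Desnanot--Jacobi identity gives $-D\det\G(S,y)=n_1n_2n_3-t^2$.
\end{proof}

\begin{lemma}\label{lem.dual}
Let $P$ be an invertible symmetric $3\times3$ matrix, $R=P^{-1}$, $v$ a vector and $\nu\neq0$ a scalar. Put
\begin{align*}
S^*&=(1+v^TX)^2+\nu\,(X^TPX+2X_1X_2X_3),\\
S'&=\nu+(X+v)^TR\,(X+v)+2X_1X_2X_3 .
\end{align*}
Then $\varphi_{S'}(x)=-\nu^{-2}\det(R)\,x^4\varphi_{S^*}(1/x)$.
\end{lemma}

\begin{proof}
Let $I'$ be the symmetric $3\times 3$ matrix of the form $2X_2X_3$. Put $P_x=P+I'/x$, $\ell=v+(x,0,0)^T$ and $\xi=P_x^{-1}\ell$. Homogenize the conic $S^*(1/x,X_2,X_3)$ by a variable $X_0$. In the coordinates $(X_0/x,X_2,X_3)$ its matrix is $\ell\ell^T+\nu P_x$. Hence
\[ \varphi_{S^*}(1/x)=x^{-2}\nu^2\det(P_x)\,(\nu+\ell^T\xi). \]
On the other hand, with $X'=(0,X_2,X_3)^T$,
\[ S'(x,X_2,X_3)=\nu+(\ell+X')^TR\,(\ell+X')+x\,X'^{\,T}I'X' . \]
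The determinant of an affine conic is the product of its critical value and the determinant of its quadratic part. Here the critical point is $X'=-I'\xi/x$, where $\ell+X'=P\xi$, and the critical value is $\nu+\ell^T\xi$. The quadratic part has determinant
\[ R_{22}R_{33}-(R_{23}+x)^2=P_{11}\det R-2R_{23}x-x^2=-x^2\det(R)\det(P_x). \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.duality}]
Let
\[ S=2X_1X_2X_3+\textstyle\sum X_i^2+2\sum\beta_iX_i+\gamma,\qquad\gamma=\Delta+2\beta_0-1, \]
and $\G=\G(S,1-\beta_0)$. By Lemma~\ref{lem.fricke}, the relations~\eqref{e.z} and~\eqref{e.w} say that
\[ z^2=S(p),\qquad w^2=\det\G . \]

\emph{Step 1: expansion at $p$.} Put $\lambda_i=wh_i$. The reflections act on $\lambda_i$ by the same signs as on $p_i$ and $\beta_i$, and $s_1s_2s_3$ fixes $p_i,\beta_i,\lambda_i,\beta_0,\gamma$. So $\mathbb K$ is generated by $\beta_0$ and $\eta_0:=w/z^3$ over the fixed field $\mathbb K_0$ of $\ang{s_1,s_2,s_3}$ in $k(p_i,\beta_i,\lambda_i,\gamma)$. Write
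\begin{align*}
S^*&:=z^{-2}S(p_1+\lambda_1X_1,\,p_2+\lambda_2X_2,\,p_3+\lambda_3X_3)\\
&\phantom{:}=1+2v^TX+X^TBX+2\nu X_1X_2X_3 .
\end{align*}
Explicitly,
\[ \nu=\frac{\lambda_1\lambda_2\lambda_3}{z^2},\quad B_{ii}=\frac{\lambda_i^2}{z^2},\quad B_{jl}=\frac{p_i\lambda_j\lambda_l}{z^2},\quad v_i=\frac{\lambda_i(p_i+p_jp_l+\beta_i)}{z^2}. \]
These ten coefficients generate $\mathbb K_0$. Indeed, from them we recover in turn $z^2=\nu^2/\prod B_{ii}$, then $\lambda_i^2$, $\lambda_1\lambda_2\lambda_3$, $p_i/\lambda_i$, $\beta_i/\lambda_i$, and finally $\gamma$ from $z^2=S(p)$. In particular they are algebraically independent. With $P=(B-vv^T)/\nu$, the polynomial $S^*$ has the form required in Lemma~\ref{lem.dual}.

We have $\nu^{-2}\varphi_{S^*}(x)=(\lambda_1z)^{-2}\varphi_S(p_1+\lambda_1x)$. A Gram matrix of this quartic is
\[ \G^*=(\lambda_1z)^{-2}\,\Theta_{p_1,\lambda_1}^T\G\,\Theta_{p_1,\lambda_1}. \]
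By~\eqref{e.corner} and~\eqref{e.quartic}, its corner is
\[ \frac{1-\beta_0-\beta_1p_1-p_1^2}{z^2}=y^*-v_1P_{23},\quad\text{where}\quad y^*=\frac{1-\beta_0+p_1p_2p_3}{z^2}-\frac{v_1v_2v_3}{\nu}. \]
The element $y^*$ is fixed by $\Sym_3$, the entries of $\G^*$ lie in $F$, and
\[ \mathbb K=k(P,v,\nu,y^*,\eta_0). \]
The leading minors of $\G^*$ are $-\lambda_1^2/z^2$, $\lambda_1^2(\Delta-\beta_1^2)/z^4$ and $\eta_0^2$. Since $z^2,w^2\in K$, Proposition~\ref{prop.planes}(c) gives
\[ [\G^*]=\big(\lambda_1^2(\beta_1^2-\Delta),\ h_1^2\big)\simeq Q . \]

\emph{Step 2: the dual cubic.} Let $R$ and $S'$ be as in Lemma~\ref{lem.dual}. Reverse the order of the rows and of the columns of $\G^*$, and multiply by $-\det R$. By the lemma, the result is $\G(S',y')$ with $y'=-\det(R)(y^*-v_1P_{23})$.

Put $\alpha_i=R_{ii}$, $\rho_i=R_{jl}$ and $S''(X)=S'(X-\rho)$. Then
\[ S''=2X_1X_2X_3+\textstyle\sum\alpha_iX_i^2+2\sum b_iX_i+\gamma'', \]
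where $b_i=(Rv)_i-\alpha_i\rho_i-\rho_j\rho_l$ and $\gamma''-\nu\in k(R,v)$. We have $\varphi_{S''}(x)=\varphi_{S'}(x-\rho_1)$, so $\G(S',y')$ is congruent over $F$, by a unipotent matrix, to some $\G(S'',y)$. Applying~\eqref{e.corner} and~\eqref{e.quartic} to the inverse translation, we find $y'=y-\alpha_1\rho_1^2-b_1\rho_1$. Since $\det(R)P_{23}=\rho_2\rho_3-\alpha_1\rho_1$, this yields
\[ y=-\det(R)\,y^*+\rho_2\rho_3v_1+\rho_1\rho_3v_2+\rho_1\rho_2v_3-\rho_1\rho_2\rho_3 . \]
Thus $y$ is fixed by $\Sym_3$, although its construction singled out the index $1$.

Define $D$, $t$ and $n_i$ from $(S'',y)$ as in Lemma~\ref{lem.fricke}. The substitutions
\[ (P,v,\nu,y^*)\mapsto(R,b,\gamma'',y)\mapsto(R,b,D,t) \]
are birational and $\Sym_3$-equivariant, and $\det\G(S'',y)=-\det(R)^3\eta_0^2$. Lemma~\ref{lem.fricke} now shows that $\mathbb K=k(R,b,D,t,\eta_0)$, where
\[ t^2+D\det(R)^3\eta_0^2=n_1n_2n_3\qquad\text{and}\qquad Q\simeq\big(n_1,\ -\alpha_1\det(R)\,\eta_0^2\big). \]
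The group $\Sym_3$ permutes the indices, fixes $D$ and $t$, and acts on $\eta_0$ by the sign character.

\smallskip
\emph{Step 3: three traceless matrices.} Adjoin a variable $\theta$ on which $\Sym_3$ acts by the sign character. Then $\mathbb K(\theta)^{\Sym_3}=K(\theta\eta_0)$. Put
\[ s=-\det(R)/\theta^2,\quad M=R/s,\quad \tau=\theta/s,\quad d=sD,\quad\eta=\theta\eta_0\det R . \]
Then $\mathbb K(\theta)=k(M,\tau,b,d,t,\eta,s)$, the elements $d,t,\eta,s$ are fixed by $\Sym_3$, and
\[ \tau^2=-\det M,\qquad t^2-d\eta^2=\textstyle\prod(b_i^2-dM_{ii}),\qquad Q\simeq(M_{11},\ b_1^2-dM_{11}). \]
The transcendence degree is $12$, so there are no further relations. Finally, $k(M,\tau)$ is $\Sym_3$-equivariantly isomorphic to $k(\sltwo^3)^{\PGL_2}$, by $M_{ij}=\frac12\tr(g_ig_j)$ and $\tau=\frac12\tr(g_1g_2g_3)$. Hence $K(\theta\eta_0)\simeq K_1(s)$.
\end{proof}

\section{The Noether Problem for ${}^2E_6$}\label{sect.e6}

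Let $\cZ_a\subset\cZ$ be given by $d=a$, and put $K_a=k(\cZ_a)^{\PGL_2\times\Sym_3}$. The variable $d$ was produced by the duality, and so far it has nothing to do with $a$. We first show that it can be exchanged for $a$.

\begin{prop}\label{prop.exchange}
$BG_a\approx K_a$.
\end{prop}

\begin{proof}
Let $K_0=k(\sltwo^3)^{\PGL_2\times\Sym_3}$, let $F_0$ be its cubic extension fixed by $(23)$, and let $m=g_1^2\in F_0$. We write $\Nm$ for the norm of $F_0/K_0$ and of its base changes. By Galois descent, $(b_1,b_2,b_3)$ becomes a generic element $b$ of the $K_0$-space $F_0$. So $K_1$ is the function field, over $K_0(b,d)$, of the conic of $(d,\Nm(b^2-dm))$. Similarly, $K_a$ is the function field, over $K_0(b')$, of the conic of $(a,\Nm(b'^2-am))$, where $b'$ is another generic element.

Put $n=b^2-dm$ and $n'=b'^2-am$. Let $\mathcal T$ be the $K_0$-variety
\[ n'=n\,(u^2-mu'^2),\qquad b,b',u,u'\in F_0,\quad d\in K_0 . \]
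Over $F_0(\mathcal T)$ we have $(d,n)\simeq(m,n)\simeq(m,n')\simeq(a,n')$. Taking corestrictions, we see that the two conics above become isomorphic over $K_0(\mathcal T)$. Let $\Omega$ be the function field of this conic over $K_0(\mathcal T)$. It is an extension of both $K_1$ and $K_a$.

Over $K_1$, the field $\Omega$ is the function field of the generic fiber of $\mathcal T$ over $(b,d)$. Let $\mathbf i,\mathbf j$ be standard generators of $Q=(m,n)$. The pure quaternion $(b'/m)\mathbf i+u'\mathbf j+(u/m)\mathbf{ij}$ has square
\[ \big(b'^2-n(u^2-mu'^2)\big)/m . \]
So the fiber is $\cP_a(Q)$. By Propositions~\ref{prop.reduction} and~\ref{prop.duality}, $\Omega\approx BG_a$.

Over $K_a$, the field $\Omega$ is the function field of the generic fiber of $\mathcal T$ over $b'$. Replacing $u+u'\sqrt m$ by its inverse, we write the equation as $b^2-dm=n'(u^2-mu'^2)$. The same computation identifies this variety with $\Sigma(Q')$, where $Q'=(m,n')$. The corestriction of $Q'$ is equivalent to $(a,\Nm(n'))$, which is split over $K_a$. By Lemma~\ref{lem.sigma}, $\Omega\approx K_a$.
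\end{proof}

Next we remove the action of $\Sym_3$, by diagonalizing a hermitian form in two different ways.

\begin{prop}\label{prop.untwist}
$K_a\approx k(\cZ_a)^{\PGL_2}$.
\end{prop}

\begin{proof}
Let $L=k[\sqrt a\,]$ and $B=\operatorname{M}_2(L)$. For $x\in B$, let $\bar x$ be the adjugate matrix, and let $x^*$ be the conjugate of $\bar x$ over $k$. The elements with $h^*=h$ are the $h=b+\sqrt a\,g$ with $b\in k$ and $g\in\sltwo$, and then $\det h=b^2-ag^2$. So $\cZ_a$ is the variety of tuples $(h_1,h_2,h_3,\zeta)$, with $h_i^*=h_i$ and $\zeta\in L$, such that $\prod\det h_i=\Nm_{L/k}(\zeta)$.

Extend both involutions to $\operatorname{M}_3(B)=\operatorname{M}_6(L)$ by transposing the blocks. Consider the $k$-varieties
\begin{gather*}
\mathcal H=\{(h,\zeta)\in\operatorname{M}_3(B)\times L : h^*=h,\ \det h=\Nm_{L/k}(\zeta)\},\\
\Lambda=\{\omega\in\operatorname{M}_3(B) : \bar\omega=\omega\}.
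\end{gather*}
The group $\PGL_2$ acts on both by conjugating the blocks. By the Gram--Schmidt process, a general hermitian $h$ is uniquely of the form $u^*\diag(h_i)u$, with $u$ block upper unitriangular. So $\mathcal H$ is equivariantly birational to $\cZ_a\times B^3$.

Now let $\Gamma\simeq B^6$ be the space of matrices in $\operatorname{M}_3(B)$ whose first block column is $(1,1,1)^T$. Consider the map $\cZ_a\times L^3\times\Gamma\to\mathcal H\times\Lambda$ given by
\[ \big((h_i),\zeta,(\ell_i),g\big)\mapsto\big(g^*\diag(h_i)\,g,\ \zeta\det g,\ \bar g\diag(\ell_i)\,g\big). \]
It is $\PGL_2$-equivariant. It is invariant under $\Sym_3$, which permutes the $h_i$, the $\ell_i$ and the block rows of $g$; note that this does not change $\det g$. We claim that the induced map from $(\cZ_a\times L^3\times\Gamma)/\Sym_3$ is birational.

To check this we may assume that $k=\kbar$, so that $L=k\times k$. Then $h$ is a pairing between two $6$-dimensional spaces, $\omega$ is a pair of alternating forms $\omega_1,\omega_2$ on them, and $g$ is a choice of coordinates on both. A general $h$ identifies the second space with the dual of the first. Thus the first space carries a general pair of alternating forms $\omega_1,\omega_2^{-1}$. Such a pair has a unique decomposition into three planes orthogonal for both forms. These planes are the radicals of the members of the pencil given by the three distinct roots of its Pfaffian. Once they are ordered, $g$ is determined up to left multiplication by a block diagonal matrix, and the condition on the first block column fixes it uniquely. This gives a rational inverse on the generically \'etale cover that orders the roots, and proves the claim.

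Hence $(\cZ_a\times L^3\times B^6)/\Sym_3$ and $\cZ_a\times B^3\times\Lambda$ are $\PGL_2$-equivariantly birational. Since $\PGL_2\times\Sym_3$ acts generically freely on $\cZ_a$, and linearly on $L^3\times B^6$, the no-name lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
By Propositions~\ref{prop.exchange} and~\ref{prop.untwist}, it suffices to show that $k(\cZ_a)^{\PGL_2}$ is rational. Write
\[ g_2=e_0g_1+\mathbf j,\qquad g_3=e_1g_1+e_2\mathbf j+e_3g_1\mathbf j, \]
where $\mathbf j$ anticommutes with $g_1$, and put $m=g_1^2$, $m'=\mathbf j^2$. The field $k(\sltwo^3)^{\PGL_2}$ is freely generated by $m,m',e_0,\dots,e_3$. The three factors in~\eqref{e.Z} are
\begin{gather*}
n_1=b_1^2-am,\qquad n_2=b_2^2-ae_0^2m-am',\\
n_3=b_3^2-ae_1^2m-am'(e_2^2-e_3^2m).
\end{gather*}
After the substitution $\zeta=n_1n_2\zeta'$, the equation of $\cZ_a$ becomes
\[ n_3=n_1n_2\Nm_{L/k}(\zeta'). \]
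It has degree one in $m'$. Solving for $m'$, we see that the remaining variables freely generate $k(\cZ_a)^{\PGL_2}$.
\end{proof}

\section{The Noether Problem for the other exceptional types}\label{sect.rest}

\begin{prop}\label{prop.d4}
Let $G$ be either $H\rtimes\Sym_3$, or the twist of $H$ by the $\Sym_3$-torsor attached to a cubic \'etale $k$-algebra. Then $BG$ is stably rational.
\end{prop}

\begin{proof}
Let $O$ be the representation $O_1\oplus O_2\oplus O_3$, twisted in the second case. Over $\kbar$, fixing general vectors $x_1,x_2,x_3$ in turn gives the chain of stabilizers $\Spin_8\supset\Spin_7\supset G_2\supset\SL_3$, whose successive quotients are affine quadrics. So a general fiber of $(q(x_1),q(x_2),q(x_3),T)$ is isomorphic to $H/\SL_3$. It follows that $K'=k(O)^G$ is the function field of $\mathbb A^3/\Sym_3\times\mathbb A^1$ in the first case, and of a $4$-dimensional vector space in the second. Thus $K'$ is rational.

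Over a dense open subset of $O$, let $E$ be the $G$-vector bundle whose fiber is the sum of the orthogonal complements of the planes spanned by $x_i$ and $x_jx_l$ in $O_i$. The stabilizer $\SL_3$ acts on this fiber as on three vectors and three covectors. Hence $G$ acts generically freely on $E$. Since $O\oplus O$ is birationally a vector bundle over $E$, we have $BG\approx k(E)^G$.

Let $\mathcal A$ be the graded $K'$-algebra of invariant rational functions on $E$ that are polynomial on the fibers. Over an algebraic closure of $K'$ it becomes the ring of $\SL_3$-invariants of three vectors and three covectors. In particular, its field of fractions is $k(E)^G$. This classical ring is generated by nine pairings and two determinants, with the single relation that the product of the determinants equals the determinant of the pairings~\cite{dcp}. Therefore $\mathcal A$ is generated by nine elements $y$ of degree $2$ and two elements $y'$ of degree $3$, with a single relation $f_2(y')=f_3(y)$, where $f_2$ and $f_3$ are forms of degrees $2$ and $3$. Projection from the origin shows that this hypersurface is rational over $K'$.
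\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.all}]
For $G_2$ see~\cite[Proposition 6.1]{rs}. Both types of $E_6$ are covered by Theorem~\ref{thm.main}.

The group $\Sym_3$ centralizes a split $G_2\subset H$. So the twist of $H$ by a cubic field has $k$-rank at least $2$, and is the quasi-split trialitarian group attached to that field. Proposition~\ref{prop.d4} applies to it.

For $F_4$, apply Lemma~\ref{lem.slice} to $k^3\subset J$. At a point $(\xi_1,\xi_2,\xi_3)$, the map in condition (i) is, up to a non-zero constant, multiplication by $\xi_j-\xi_l$ on $O_i$. Hence $BF_4\approx B(H\rtimes\Sym_3)$, which is stably rational by Proposition~\ref{prop.d4}.

Finally, $BE_7\approx K\approx K_1$ by Propositions~\ref{prop.reduction} and~\ref{prop.duality}. The field $K_1$ is the field $K_a$ formed over the base field $k(d)$, with $a=d$. By Section~\ref{sect.e6} it is stably rational over $k(d)$, and hence over $k$.
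\end{proof}

\end{document}
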